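\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\tr}{tr}

\title[Quantitative Helly and Steinitz theorems]{Quantitative Helly and Steinitz theorems\\ up to a power of $\log\log d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sparse approximation theorem for zonotopes whose generators sum to zero, in which at most $2d$ generators are kept. It implies that a finite family of convex bodies in $\R^d$ with intersection $K$ has at most $2d$ members whose intersection has diameter $O(\sqrt d\,(\log\log d)^C)\diam K$. It also implies that a polytope containing the unit ball has at most $2d$ vertices whose convex hull contains the concentric ball of radius $\Omega(d^{-1/2}(\log\log d)^{-C})$. Up to the power of $\log\log d$, both estimates are sharp and confirm conjectures of B\'ar\'any, Katchalski and Pach.
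\end{abstract}

\maketitle

\section{History and results}

Quantitative versions of Helly's theorem go back to B\'ar\'any, Katchalski and Pach~\cite{BKP}. Let $\delta(d)$ be the least number with the following property: whenever finitely many closed convex sets in $\R^d$ intersect in a convex body $K$, some at most $2d$ of them have an intersection of diameter at most $\delta(d)\diam K$. The facets of a cube show that $2d$ cannot be lowered. It was proved in~\cite{BKP} that $\delta(d)\le d^{2d}$, and conjectured that $\delta(d)$ has order $\sqrt d$.

The first polynomial estimate, of order $d^{11/2}$, is due to Brazitikos~\cite{B}. Ivanov and Nasz\'odi~\cite{IN1} showed that $c\sqrt d\le\delta(d)\le(2d)^3$. Almendra-Hern\'andez, Ambrus and Kendall~\cite{AAK} obtained $\delta(d)\le 2d^2$, which is the best published bound known to us. The conjectured order was reached by Dillon and Sober\'on~\cite{DS} for much larger subfamilies. For the analogous problem on volume, Friedland~\cite{F} recently obtained the optimal order with $O(d)$ sets.

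The polar question is the quantitative Steinitz problem. If a polytope contains the unit ball $B^d$, how large a concentric ball can be found in the convex hull of $2d$ of its vertices? The radius $cd^{-1/2}$ was conjectured in~\cite{BKP}. Ivanov and Nasz\'odi~\cite{IN2} achieved $cd^{-2}$, and by a theorem of Ivanov~\cite{I} one cannot exceed $d^{-1/2}$.

We prove both conjectures up to the factor
\[
\Lambda(d)=C(\log\log 16d)^C,
\]
where $C$ is an absolute constant. Everything is derived from the following result.

\begin{theorem}\label{thm:zon}
Let $x_1,\dots,x_m\in\R^d$ and $\mu_1,\dots,\mu_m\ge0$ satisfy $\sum\mu_ix_i=0$. Then there are $w_1,\dots,w_m\ge0$, at most $2d$ of them non-zero, such that
\[
\sum w_ix_i=0,\qquad \sum w_i[-x_i,x_i]\supseteq\sum\mu_i[-x_i,x_i],\qquad \sum w_i\le\Lambda(d)\sum\mu_i .
\]
\end{theorem}

Our first consequence is Conjecture~5 of~\cite{AAK} up to the factor $\Lambda(d)$.

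\begin{corollary}\label{cor:john}
Let $u_i\in S^{d-1}$ and $\alpha_i>0$ satisfy $\sum\alpha_iu_i=0$ and $\sum\alpha_iu_i\otimes u_i=I_d$. Then $B^d\subseteq 2\Lambda(d)\,d\,\conv\{u_i:i\in\sigma\}$ for some $\sigma$ with $|\sigma|\le2d$.
\end{corollary}

\begin{corollary}\label{cor:st}
Every convex polytope containing $B^d$ has at most $2d$ vertices whose convex hull $Q'$ satisfies $B^d\subseteq\Lambda(d)\sqrt{2\pi d}\;Q'$.
\end{corollary}

We write $K_\sigma=\bigcap_{i\in\sigma}K_i$. Our Helly-type result reads as follows.

\begin{theorem}\label{thm:helly}
Let $K_1,\dots,K_n$ be closed convex sets in $\R^d$ whose intersection $K$ is a convex body. Then there is a set $\sigma$ of at most $2d$ indices with
\[
\diam K_\sigma\le 6\Lambda(d)\sqrt d\,\diam K .
\]
\end{theorem}

The proof of Theorem~\ref{thm:zon} repeatedly halves the number $s$ of vectors in excess of $2d$. One halving costs a constant factor, so the losses must be kept from accumulating. We show that either the whole excess can be removed at once, or all but $O(s)$ of the current vectors form nearly antipodal pairs. In the second case the original vectors $x_i$ essentially cluster along these pairs. We then make a fresh selection from the $x_i$, which erases the earlier losses.

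We have not been able to remove $\Lambda(d)$ altogether. The following statement would settle the three conjectures above.

\begin{conjecture}\label{conj}
Theorem~\ref{thm:zon} holds with an absolute constant in place of $\Lambda(d)$.
\end{conjecture}

Approximation of zonotopes by $O(d)$ of their generators is due to Reis and Rothvoss~\cite{RR}. Lemma~\ref{lem:col} below combines a volume argument modelled on theirs with the penalized optimization used by Friedland~\cite{F} for matrices. Projecting a Gaussian vector onto a polytope to obtain a partial colouring is an idea of Rothvoss~\cite{R}.

\section{Proofs}

Throughout, $C,c>0$ are absolute constants that may change from line to line. In Theorem~\ref{thm:zon} we may assume that all $\mu_i$ are positive, $\sum\mu_i=1$, and the $x_i$ span $\R^d$.

A \emph{point} is a vector $tx_i$ with $t>0$, and its \emph{cost} is $t$. Families are finite and may have repetitions. For a family $Y$ of vectors and $z\in\R^Y$, put
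\[
\Sigma Y=\sum_{y\in Y}y,\quad Yz=\sum_{y\in Y}z_yy,\quad Z(Y)=\sum_{y\in Y}[-y,y],\quad h_Y(\xi)=\sum_{y\in Y}|\ip y\xi| .
\]
For $w\ge0$, the family $wY$ consists of the vectors $w_yy$ with $w_y\ne0$. We call $Y$ \emph{balanced} if $\Sigma Y=0$. We call $z$ a \emph{dependence} if $Yz=0$, and \emph{bounded} if $\|z\|_\infty\le1$. A balanced family $Y$ of points can be \emph{finished at loss $H$} if there is a balanced family $Y'$ of at most $2d$ points with $Z(Y')\supseteq Z(Y)$ and $\cost Y'\le H\cost Y$. We have to finish $M=(\mu_ix_i)_i$ at loss $\Lambda(d)$.

We often use that at least $D$ constraints are tight at a vertex of a polytope in a $D$-dimensional space. In particular, a $D$-dimensional subspace of $\R^n$ contains a bounded vector with at least $D$ coordinates $\pm1$.

\subsection{Partial colouring}

\begin{lemma}\label{lem:col}
There is an absolute constant $C_0$ with the following property. Let $0<\delta\le1/2$ and $k\le\delta^{C_0}n$. Let $U=(u_1,\dots,u_n)$ be vectors in $\R^d$, and let $W=-W\subset\R^d$ be compact and convex. Let $A=\{z\in E:|\varphi_j(z)|\le1\text{ for all }j\}$, where $E\subseteq\R^n$ is a subspace of codimension at most $k$ and the $\varphi_j$ are finitely many linear forms. Assume that $Uz\in W$ for $z\in A$, and that at most $k$ constraints are tight at any $z\in A$ with $\|z\|_\infty\le\delta^{-C_0}$.

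Then every subspace $E'$ of dimension at least $n/4$ contains a bounded $z\in A$ with at least $n/10$ coordinates equal to $-1$, such that
\[
|h_{(1+z)U}-h_U|\le\delta h_U+h_W ,
\]
where $h_W$ is the support function of $W$.
\end{lemma}

\begin{proof}
Put $\rho=\delta/3$, $\lambda=(\rho/600)^2$, $R=8/\lambda$, $Q=[-1,1]^n$ and $B=(A+\rho Q)\cap RQ$. We first show that
\begin{equation}\label{eq:volB}
\vol B\ge e^{-\lambda n}\vol((R+4)Q).
\end{equation}
Let $x$ be uniform in $RQ$, and let $x-D(x)$ be its nearest point in $A\cap2RQ$. The map $D$ is Lipschitz. Almost everywhere, its derivative is the orthogonal projection along the face containing $x-D(x)$, so $\operatorname{div}D\le2k+|D|^2/R^2$. Integration by parts gives
\[
\E|D|^2\le\E\ip xD=\tfrac12\sum_i\E(R^2-x_i^2)\partial_iD_i\le kR^2+\tfrac12\E|D|^2 .
\]
If $k=0$, then $B=RQ$ and \eqref{eq:volB} follows. Otherwise, $|D|^2\le4kR^2$ with probability at least $1/2$. Rounding the coordinates of such a $D/\rho$ towards zero gives an integer vector of $\ell_1$-norm at most $4kR^2/\rho^2$. For large $C_0$ there are at most $e^{\lambda n/2}/2$ such vectors. Hence a translate of $A+\rho Q$ covers a fraction $e^{-\lambda n/2}$ of $RQ$. By symmetry and the Brunn--Minkowski inequality, so does $A+\rho Q$. This proves \eqref{eq:volB}.

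For $z\in2Q$ let
\[
\Phi_0(z)=\vol\Big\{q:\ q+(2-\rho)Q\subseteq B+\prod_i[-2-z_i,2+z_i]\Big\}.
\]
This function is increasing, and log-concave by Brunn--Minkowski. It is also convex in each $z_i$ separately. Indeed, a line parallel to the $i$th axis either misses the set above for all $z_i$, or meets it in length $(b+2z_i)_+$ with $b$ independent of $z_i$. We have $\Phi_0\le\vol((R+4)Q)$, and $\Phi_0(z)\ge\vol B$ if all $z_i\ge-\rho$.

Let $\Phi$ be the convolution of $\Phi_0$ with a smooth log-concave probability density supported in $\frac\rho4Q$. Near $Q$, it is still increasing, log-concave and separately convex. If $\Phi(z)>0$, then $\Phi_0(z+\frac\rho4\mathbf 1)>0$, and the symmetric convex set defining this value contains $0$. Applying $U$ to the resulting inclusion gives
\begin{equation}\label{eq:onesided}
h_{(1+z)U}\ge(1-\delta)h_U-h_W .
\end{equation}

Let $z$ maximize $\log\Phi(z)+\log\Phi(-z)+\lambda|z|^2$ on $E'\cap A\cap Q$. Then \eqref{eq:onesided} holds for $z$ and for $-z$, which is the required estimate. Put $g^\pm=(\nabla\log\Phi)(\pm z)\ge0$ and $g=g^++g^-$. Shrinking $z$ is feasible, so $\ip{g^+-g^-}z\ge-2\lambda n$. Concavity of $\log\Phi$, applied between $\pm z$ and $-\frac\rho2\mathbf 1$, and \eqref{eq:volB} give $\frac\rho2\sum g_i^\pm\le\lambda n\mp\ip{g^\pm}z$. Therefore $\sum g_i\le8\lambda n/\rho$.

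The matrix $G=-(\nabla^2\log\Phi)(z)-(\nabla^2\log\Phi)(-z)$ is positive semidefinite, and $G_{ii}\le g_i^2$ by separate convexity. Thus $\tr G^{1/2}\le\sum\sqrt{G_{ii}}\le8\lambda n/\rho$. By maximality, $\ip{Gv}v\ge2\lambda|v|^2$ for $v$ parallel to the smallest face containing $z$. This face therefore has dimension at most $6\sqrt\lambda\,n/\rho=n/100$. So at least $n/4-2k-n/100\ge n/5$ coordinates of $z$ are $\pm1$. Change the sign of $z$ if necessary.
\end{proof}

\begin{corollary}\label{cor:rem}
Let $\K$ be a space of dependences of a family $Y$, and let $I\subseteq Y$, $|I|=N$.
\begin{enumerate}
\item[(a)] Let $0<\eps\le1/2$, $H\ge1$ and $k\le c\eps N$. Assume that the projection of $\K$ to $\R^I$ has codimension at most $k$. Assume also that every $z\in\K$ with $\|z_I\|_\infty\le1$ and $\|z\|_\infty\le H$ has at most $k$ coordinates of modulus $H$ outside $I$. Then $Z(Y)\subseteq\eps^{-C}HZ(Y\setminus I')$ for some $I'\subseteq I$ with $|I'|\ge(1-\eps)N$.
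\item[(b)] Assume that $|z_I|$ is a norm on $\K$, and let $g_y\in\K$ represent the form $z\mapsto z_y$ in this Euclidean structure. Let $F\subseteq I$ consist of at least $\gamma N$ members with $|g_y|^2\ge\gamma$. If every bounded $z\in\K$ has at most $c(\gamma)N$ coordinates $\pm1$ outside $I$, then $Z(Y)\subseteq C(\gamma)Z(Y\setminus F')$ for some $F'\subseteq F$ with $|F'|\ge c(\gamma)N$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Extend the vectors of the projection linearly to $\K$. Apply Lemma~\ref{lem:col} with $\delta=1/2$, $W=2^{C_0}HZ(Y\setminus I)$ and the forms $z_y/(2^{C_0}H)$, $y\notin I$. It shows that any $S\subseteq I$ with $|S|\ge\eps N$ has a subset $S'$ with $|S'|\le0.9|S|$ and $Z(S)\subseteq4Z(S')+2W$. Iterate.

(b) We have $\sum_{y\in I}g_y\otimes g_y=\mathrm{Id}$. The Bourgain--Tzafriri theorem~\cite{BT} states that among $n$ unit vectors $v_i$ with $\|\sum v_i\otimes v_i\|\le b$, there are at least $cn/b$ for which $|\sum t_iv_i|\ge c|t|$ for all $t$. So there is $S\subseteq F$ with $|S|\ge c\gamma^2N$ such that each $t\in\R^S$ extends linearly to $z\in\K$ with $|z_I|\le C\gamma^{-1/2}|t|$. For bounded $t$, at most $CN/(\gamma H^2)$ coordinates in $I$ reach modulus $H$. Apply (a) to $S$ with a large $H=C(\gamma)$.
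\end{proof}

Let $g$ be a standard Gaussian vector, and let $z$ be the nearest point to $tg$ in a symmetric polytope. Since $z$ is an odd $t$-Lipschitz function of $g$, the Gaussian Poincar\'e and concentration inequalities and integration by parts give
\begin{equation}\label{eq:gauss}
\E\ip vz^2\le t^2|v|^2,\qquad \Pr(|\ip vz|\ge a)\le2e^{-a^2/(2t^2|v|^2)},\qquad \E\,zg^{\mathsf T}=t\,\E P_z .
\end{equation}
Here $P_z$ is the orthogonal projection onto the direction space of the smallest face containing $z$.

\begin{lemma}\label{lem:avg}
Let $0<\eps\le1$, and let $Q\subseteq\R^r$ be symmetric and convex. Assume that every vector in $Q$ has at most $n$ coordinates of modulus at least $\eps^2/300$. Then there is a set $\sigma$ with $|\sigma|\le1.02n$, outside which every vector in $Q$ has at most $\eps n$ coordinates of modulus at least $\eps$.
\end{lemma}

\begin{proof}
Start with $\sigma=\emptyset$. While some $z^a\in Q$ violates the conclusion, add its coordinates of modulus at least $\eps$ to $\sigma$, doing this at most $T=\lceil2/\eps\rceil$ times. For independent $t_a$ uniform in $[-1,1]$, each $\sigma$-coordinate of $\frac1T\sum t_az^a\in Q$ has modulus at least $\eps/(100T)$ with probability at least $0.99$. Hence $0.99|\sigma|\le n$. In particular, the process stopped in fewer than $T$ steps.
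\end{proof}

\subsection{A family that cannot be finished consists of pairs}

In this subsection, $Y$ is a balanced family of more than $2d$ points. A \emph{matching} is a set of disjoint ordered pairs $(a,b)$ of members of $Y$. It has property $P(n,\kappa)$ if at most $n$ members are unmatched, and every bounded dependence $z$ satisfies $|z_a-z_b|\ge\kappa$ for at most $n$ pairs.

For a set $\sigma$ of pairs, let $\K(\sigma)$ be the space of dependences that vanish on the unmatched members and on the second members of the pairs outside $\sigma$. The space of all dependences has dimension at least $|Y|/2$. Thus $P(n,\kappa)$ implies $\dim\K(\sigma)\ge|\sigma|-n$. It also implies that a bounded $z\in\K(\sigma)$ has at most $n$ coordinates of modulus at least $\kappa$ outside $\sigma$.

\begin{lemma}\label{lem:del}
Assume $P(n,\kappa)$, where $n,H\ge1$ and $\kappa\le1/(400H)$. Let $\sigma$ be a set of $N$ pairs.
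\begin{enumerate}
\item[(a)] If $Z(Y)\subseteq LZ(Y\setminus\bigcup\sigma)$ and $N\ge2n+2(|Y|-2d)$, then $Y$ can be finished at loss $4L$.
\item[(b)] Write the pairs of $\sigma$ as $\{p_j,q_j\}$, in either order. Let $0<\eta\le1$, $\tau_j\in[1/2,2]$ and $w\in[1,\infty)^Y$ satisfy $w_{p_j}\le H$ and $w_{q_j}-\tau_jw_{p_j}\ge\eta$. Let $\K'\subseteq\K(\sigma)$ have codimension at most $k$, and let every $z\in\K'$ with $\|z\|_\infty\le200H$ satisfy $|z_{q_j}-\tau_jz_{p_j}|\ge\eta/2$ for at most $k$ indices $j$. Then there is a dependence $z$ with $\|z\|_\infty\le200H$ such that $w+z\ge0$ has at least $0.9N-C(n+k)$ zeros and $Z(Y)\subseteq(C/\eta)Z((w+z)Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a vertex $z$ of the polytope in $\K(\sigma)$ given by $|z_y|\le1$ on $\sigma$ and $|z_y|\le1/2$ elsewhere. It has at least $N-2n$ coordinates $\pm1$. One of the two families $2L(1\pm z)Y$ is as required.

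(b) We may assume that $n+k\le cN$. A bounded vector of $\K(\sigma)$ that vanishes on all $p_j$ has at most $n$ coordinates $\pm1$. Hence the projection of $\K(\sigma)$ to the coordinates $p_j$ has codimension at most $2n$. Corollary~\ref{cor:rem}(a), with $2$ in place of $H$, gives $\sigma'\subseteq\sigma$ with $|\sigma'|\ge0.99N$ and $Z(Y)\subseteq CZ(Y\setminus\{p_j:j\in\sigma'\})$.

Take a vertex of the polytope in $\K'\cap\K(\sigma')$ given by $|z_y|\le1/2$ outside $\sigma'$ and by
\[
-1\le\frac{z_{p_j}}{w_{p_j}}\le99,\qquad|z_{q_j}-\tau_jz_{p_j}|\le\frac\eta2\quad(j\in\sigma'),\qquad\sum_{j\in\sigma'}\frac{z_{p_j}}{w_{p_j}}=0 .
\]
It has $\|z\|_\infty\le200H$. So at least $|\sigma'|-2n-2k-1$ of the ratios $z_{p_j}/w_{p_j}$ equal $-1$ or $99$, and at most $N/100$ of them equal $99$. Apart from the $p_j$ with $j\in\sigma'$, all members keep weight at least $\eta/2$.
\end{proof}

\begin{proposition}\label{prop:pairs}
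Let $2d<|Y|\le2d+s$ and $0<\eps\le1/2$. If $Y$ cannot be finished at loss $\eps^{-C}$, then it has a matching with at most $Cs$ unmatched members, such that every bounded dependence satisfies $|z_a-z_b|\ge\eps$ for at most $\eps s$ pairs.
\end{proposition}

\begin{proof}
Put $\kappa=1/1200$.

\emph{Step 1. Let $n\ge s$ and $0<\eta\le1$. A matching with $P(n,\kappa)$ has $P(C'n,\eta)$, unless $Y$ can be finished at loss $C\eta^{-2}$. Here $C'$ does not depend on $\eta$.}

Suppose that a bounded dependence $z^0$ has $|z^0_a-z^0_b|\ge\eta$ on a set $\sigma$ of $N=C'n$ pairs, and let $I=\bigcup\sigma$. Fix a small absolute $\omega>0$, and take $C'$ large in terms of it. The vectors of $\K(\sigma)$ vanishing on $I$ form a space of dimension at most $n$. Let $\K$ be a complement of it, with norm $|z_I|$, and let $g_y$ represent the coordinates $y\in I$. Then $|g_y|\le1$. Put $\theta=c\omega^2\eta^2$, and choose $T\subseteq\sigma$ to maximize $\theta^{-|T|}$ times the volume of the parallelotope spanned by the $g_y$, $y\in\bigcup T$.

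Assume first that $|T|\ge\omega N$. By maximality, each of these $g_y$ has distance at least $\theta$ from the span of the others. So there is a linear extension map $\R^{\bigcup T}\to\K$ with Hilbert--Schmidt norm at most $\sqrt{2N}/\theta$. Its operator norm is at most $C/\theta$ on a subspace of codimension at most $c\omega N$. Corollary~\ref{cor:rem}(a) therefore applies to $\bigcup T$, with $\eps=1/4$ and $H$ a large multiple of $1/\theta$. The set it provides contains $|T|/2$ whole pairs, and Lemma~\ref{lem:del}(a) finishes $Y$.

Assume now that $|T|<\omega N$. Restrict to the $z\in\K$ vanishing on $\bigcup T$. By maximality, the two coordinate forms of each pair in $\sigma$ now span area at most $\theta$. Hence some form $f_j(z)=\alpha_jz_{a_j}+\beta_jz_{b_j}$ with $\alpha_j^2+\beta_j^2=1$ has norm at most $\sqrt\theta$. After $\omega N$ more linear conditions, we obtain a subspace $\K'$ of codimension at most $4\omega N$ in $\K(\sigma)$ on which
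\begin{equation}\label{eq:fj}
\sum_{j\in\sigma}f_j(z)^2\le\frac\theta\omega|z_I|^2 .
\end{equation}
Take a vertex of the polytope of bounded $z\in\K'$ with $|z_a-z_b|\le\kappa$ for all pairs. It has at least $0.9N$ coordinates $\pm1$, all in $I$. By \eqref{eq:fj}, at least $0.4N$ pairs contain such a coordinate and have $|f_j(z)|\le0.01$. These pairs satisfy $|\alpha_j+\beta_j|\le0.02$.

For them, the identity $\alpha_j(z^0_{a_j}-z^0_{b_j})=f_j(z^0)-z^0_{b_j}f_j(\mathbf 1)$ gives $|f_j(z^0)|+|f_j(\mathbf 1)|\ge\eta/2$. So one of the two dependences $w=2\cdot\mathbf 1\pm z^0$ has $|f_j(w)|\ge\eta/2$ on $N/5$ of these pairs. Divide $f_j$ by that coefficient which has the sign of $f_j(w)$. By \eqref{eq:fj}, Lemma~\ref{lem:del}(b) applies to these pairs with $H=3$, $k=4\omega N$ and $\eta/2$ in place of $\eta$. It deletes at least $n$ members and so finishes $Y$.

\emph{Step 2. If $n\ge Cs$ and some matching has $P(n,\kappa)$, then some matching has $P(n/2,\kappa)$, unless $Y$ can be finished at loss $C$.}

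Choose a small absolute $\gamma>0$, and then a much smaller $\eps'>0$. By Step~1 and Lemma~\ref{lem:avg}, there is a set of at most $2C'n$ pairs outside which every bounded dependence has $|z_a-z_b|\ge\eps'$ for at most $\eps'n$ pairs. Let $I$ consist of the members of these pairs and the unmatched members. Then $N=|I|\le5C'n$. We keep the pairs outside $I$ and rematch $I$. We may assume $N>n/2$.

The dependences vanishing on the second members of the pairs outside $I$ form a space of dimension at least $N/2$. It has a subspace $\K$ of dimension at least $(1/2-\gamma)N$ on which $z\mapsto z_I$ is injective. Let $P$ be the orthogonal projection of $\R^I$ onto the image of $\K$. Given a dependence $w\in[1/2,3/2]^Y$, call $i\in I$ \emph{$w$-free} if $P_{ii}\ge1/3$ and
\[
B_{ji}:=\frac{w_iP_{ji}}{w_jP_{ii}}\quad\text{satisfies}\quad|B_{ji}|\le1-\gamma\quad\text{for all }j\in I\setminus\{i\}.
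\]
We claim that $Y$ can be finished at loss $C(\gamma)$ if at least $\gamma N$ members are $w$-free.

By Corollary~\ref{cor:rem}(b), there is a set $F$ of at least $c(\gamma)N$ free members with $Z(Y)\subseteq HZ(Y\setminus F)$, where $H=C(\gamma)$. Put $\beta=\gamma/(100H)$ and $v_j=\sum_{i\in F}B_{ji}^2$, so that $\sum_jv_j\le27N$. Let $S\subseteq F$ contain each member independently with probability $p$. Delete an entry of largest modulus from each row of $(B_{ji})_{j\in I,\,i\in S}$, and let $r_j$ be the remaining row. Since $|r_j|^4\le\sum_{i\ne i'\in S}B_{ji}^2B_{ji'}^2$, we have $\E|r_j|^4\le p^2v_j^2$. Moreover,
\[
\sum_{p=1/2,\,1/4,\,\dots}\ \frac1p\sum_j\min\Big(1,\frac{p^2v_j^2}{\beta^4}\Big)\le\frac{CN}{\beta^2}.
\]
So for some $p\ge c(\gamma)$ the corresponding term is a tiny multiple of $|F|$. Hence there is a set $S$ with $|S|\ge c(\gamma)N$ and $\sum_j\min(1,|r_j|^4/\beta^4)\le c|S|$, where the absolute constant $c$ is as small as we wish.

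For $t\in\R^S$, let $z(t)\in\K$ be given by $z(t)_j=w_j\sum_iB_{ji}t_i$ for $j\in I$. Consider the polytope of bounded $t$ with $|\ip{r_j}t|\le\beta$ for $j\in I$ and $|z(t)_y|\le1/4$ for $y\notin I$. On it $\|z(t)\|_\infty\le2$, so at most $\eps'n$ constraints of the last kind are tight. Project $4g$ onto this polytope. By \eqref{eq:gauss}, the expected dimension of the face reached is at most $|S|/4$, and the expected number of tight constraints $|\ip{r_j}t|=\beta$ is at most $|S|/8$. So the polytope contains a $t$ with $|S|/2$ coordinates $\pm1$. By symmetry we may assume that $|S|/4$ of them are $-1$.

For $j\in S$ we have $|z(t)_j-w_jt_j|\le2\beta$, and outside $S$ we have $w+z(t)\ge\gamma/4$. Replace $z(t)_j$ by $w_jt_j$ on $S$. The resulting error lies in $2\beta HZ(Y\setminus F)$, so it can be corrected by changing the coordinates outside $F$ by at most $\gamma/50$. We have deleted $|S|/4\ge s$ members, and all weights outside $F$ are at least $\gamma/5$. This proves the claim.

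So assume that for every $w$, fewer than $\gamma N$ members are $w$-free. Take first $w=\mathbf 1$. If $i$ is not free and $P_{ii}\ge1/3$, then $|P_{ij}|>(1-\gamma)P_{ii}$ for some $j\ne i$. Since $P_{ii}\ge P_{ii}^2+P_{ij}^2$, this forces $P_{ii}\le1/2+\gamma$. As $\tr P\ge(1/2-\gamma)N$, we get $\sum_i|P_{ii}-1/2|\le4\gamma N$. Thus all but $5\sqrt\gamma N$ members $i$ are \emph{good}, meaning that they are not free and $|P_{ii}-1/2|\le\sqrt\gamma$.

Every row has $\sum_{j\ne i}P_{ij}^2\le1/4$. So the pairs $\{i,j\}$ with $|P_{ij}|\ge0.4$ form a matching. It covers each good $i$, and the other off-diagonal entries of row $i$ are at most $2\gamma^{1/4}$ in modulus. We keep the pairs with two good ends. At most $10\sqrt\gamma N\le n/2$ members remain unmatched.

Let $z$ be a bounded dependence and $w=\mathbf 1+z/2$. If a new pair has $|z_i-z_j|\ge\kappa$, then its end of smaller weight is $w$-free, because $\gamma$ is small compared with $\kappa$. So at most $\gamma N+\eps'n\le n/2$ pairs in total have a difference of at least $\kappa$. This completes Step~2.

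Starting from the empty matching, Step~2 leads to $P(Cs,\kappa)$. Step~1 and Lemma~\ref{lem:avg} then give the proposition, after we declare $O(s)$ further pairs unmatched.
\end{proof}

\subsection{The induction}

An \emph{$(s,L)$-system} is a balanced family $Y$ of points with $\cost Y\le1$, together with a subfamily $V$, such that
\[
|V|\le d+s,\qquad|Y\setminus V|\le d+s,\qquad Z(M)\subseteq LZ(V),\qquad Z(Y)\subseteq LZ(V).
\]

\begin{lemma}\label{lem:ends}
A $(Cd,2)$-system exists. If an $(s,L)$-system exists, then $M$ can be finished at loss $L(s+1)$.
\end{lemma}

\begin{proof}
Start from $M$. While there are $n>Cd$ members, apply Lemma~\ref{lem:col} with $A$ the space of dependences, $W=\{0\}$, $\delta=(d/n)^{1/C_0}$, and $E'$ the hyperplane that preserves the cost. The values of $\delta$ sum to at most $1/2$. Take both $Y$ and $V$ to be the resulting family.

For the second claim, let $B\subseteq V$ be a basis of maximal volume. By Cramer's rule, $Z(V)\subseteq(s+1)Z(B)$. By Carath\'eodory's argument, $\Sigma(Y\setminus B)$ is a sum of at most $d$ points of no greater total cost. Add these points to $B$ and scale by $L(s+1)$.
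\end{proof}

So we may assume that $d$ is large. Put $\ell=\log\log16d$, and call a number \emph{moderate} if it is at most a fixed power of $\ell$. Only finitely many exponents occur below, and none depends on $d$ or on the stage of the induction. We argue by contradiction:
\begin{equation}\label{eq:ass}
\text{$M$ cannot be finished at moderate loss.}
\end{equation}
Precisely, we exclude the loss $\ell^{C_*}$, where $C_*$ is chosen after all other exponents.

Let $(Y,V)$ be an $(s,L)$-system, with $L$ and $1/\eps$ moderate. Then $|Y|>2d$, and Proposition~\ref{prop:pairs} applies. By Lemma~\ref{lem:del}(a), only $O(s)$ pairs are disjoint from $V$. By counting, only $O(s)$ pairs lie inside $V$. After we discard both kinds, the following holds.
\begin{equation}\label{eq:match}
\parbox{0.86\textwidth}{At most $Cs$ members are unmatched, every pair $(a,b)$ has $a\in V$ and $b\notin V$, and every bounded dependence has $|z_a-z_b|\ge\eps$ for at most $\eps s$ pairs.}
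\end{equation}

\begin{lemma}\label{lem:red}
If $s\ge C$, $L$ is moderate and an $(s,L)$-system exists, then a $((1-c)s,CL)$-system exists.
\end{lemma}

\begin{proof}
Suppose that $|V|\ge d+s/2$. Use \eqref{eq:match} with a small constant $\eps$, and let $I$ be the set of unmatched members of $V$. A bounded dependence of $V$ has at most $\eps s$ coordinates $\pm1$ outside $I$. So $z\mapsto z_I$ is injective on a space of dependences of $V$ of dimension at least $s/3$. In the notation of Corollary~\ref{cor:rem}(b), we have $\sum_{y\in I}|g_y|^2\ge s/3$, $|g_y|\le1$ and $|I|\le Cs$. That corollary lets us move $cs$ members from $V$ to $Y\setminus V$, while $Z(V)$ shrinks by at most a constant factor.

If $|Y\setminus V|=d+e$, then $Y\setminus V$ has a bounded dependence $z$ with at least $e/2$ coordinates $-1$. Reweighting by $1+z$ halves $e$ and at most doubles each weight. Do this twice and divide the whole family by $4$.
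\end{proof}

The next proposition erases the accumulated loss.

\begin{proposition}\label{prop:reset}
There is an absolute constant $C_2$ such that the following holds for every moderate $L$. If $\ell\le s\le Cd$ and an $(s,L)$-system exists, then an $(\ell^{C_2}s,C_2)$-system exists.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:zon}]
Apply Proposition~\ref{prop:reset}, and then Lemma~\ref{lem:red} $O(\log\ell)$ times. This turns an $(s,L)$-system into an $(s/2,\ell^{C_3})$-system, where $C_3$ depends only on $C_2$. Take $L=\ell^{C_3}$ and start from Lemma~\ref{lem:ends}. We reach an $(\ell,L)$-system, which contradicts \eqref{eq:ass} by Lemma~\ref{lem:ends}.
\end{proof}

The next three subsections prove Proposition~\ref{prop:reset}.

\subsection{Coordinates and atoms}

Fix an $(s,L)$-system $(Y,V)$. We use two further parameters $\eta$ and $\eps_0$, both negative powers of $\ell$. The moderate parameters called $H$, $H'$ and $1/\theta$ from Lemma~\ref{lem:gad} onwards do not depend on them. We take $\eta$ very small compared with the reciprocals of all of these, and $\eps_0$ very small compared with $\eta$. Fix a matching satisfying \eqref{eq:match} with $\eps=\eps_0$.

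The dependences of $V$ form a space of dimension $D\le s$. There is a set $I\subseteq V$ of size $O(s)$, containing the unmatched members of $V$, such that $\|z\|_\infty\le|z_I|$ on this space. Indeed, if $|V|>2D$, choose $2D$ coordinate forms $\varphi$ maximizing $\det\sum\varphi\otimes\varphi$. In the Euclidean structure they define, one of them has squared norm at most $1/2$. Exchanging it for another form $\varphi'$ multiplies the determinant by at least $(1+|\varphi'|^2)/2$. So $|\varphi'|\le1$.

For $x\in\R^d$, let $c(x)\in\R^V$ be the solution of $Vc(x)=x$ that minimizes $|c(x)_I|$. The map $c$ is linear, and we call its coordinates \emph{rows}. For $l\in V\setminus I$, let $(a_l,b_l)$ be the pair containing $l$. Then $c(a_l)$ is the $l$th unit vector. For $y\in I$, the vector $c(y)$ is the $y$th unit vector minus the dependence whose $I$-part is nearest to it. The choice of $I$ therefore gives $\sum_{y\in V}c_l(y)^2\le2$ for every row $l$.

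For a probability vector $\beta$ on the rows, put $|x|_\beta=(\sum_l\beta_lc_l(x)^2)^{1/2}$. Suppose that $Z(U)\subseteq HZ(V)$. Test this inclusion on the forms $\sum_l\pm\sqrt{\beta_l}\,c_l$ with random signs. The Khintchine and Cauchy--Schwarz inequalities give, for every $\beta$ and every set $\sigma$ of rows,
\begin{equation}\label{eq:TB}
\sum_{u\in U}|u|_\beta\le2H\sqrt{|\operatorname{supp}\beta|+|I|},\qquad\sum_{u\in U}|c(u)_\sigma|\le2H(|\sigma|+|I|).
\end{equation}
Let $Q(U)$ be the polytope of bounded $z\in\R^U$ with $\|c(Uz)\|_\infty\le1$.

\begin{lemma}\label{lem:nuc}
Let $H\ge2$ and $\eps=H^{-40}$. Let $U$ be a family of $N$ vectors with $Z(U)\subseteq HZ(V)$, and let $\sigma$ be a set of rows with $|\sigma|+|I|\le HN$. Let $\Psi$ be a matrix with at most $HN$ rows and with $N$ columns, each of norm at most $H$. Assume that for every $z\in Q(U)$:
\begin{itemize}
\item $|c_l(Uz)|=1$ for at most $\eps N$ rows $l\notin\sigma$;
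\item $\|\Psi z\|_\infty\le H$, and at most $\eps N$ entries of $\Psi z$ have modulus at least $\eps$.
\end{itemize}
Then the nuclear norm of $\Psi$ is at most $N/H$.
\end{lemma}

\begin{proof}
Discard the $u$ with $|c(u)_\sigma|>4H^4$. By \eqref{eq:TB} there are at most $N/(2H^2)$ of them, so the nuclear norm changes by at most $N/(2H)$. Let $t=H^{-12}$, let $z$ be the projection of $tg$ onto $Q(U)$, and put $B=\E P_z$. By \eqref{eq:gauss}, the expected number of tight constraints is at most $k=(17H^8t^2+\eps)N$. Hence $\|\mathrm{Id}-B\|_{HS}^2\le k$. For any matrix $W$ of operator norm at most $1$,
\[
\tr W^{\mathsf T}\Psi=\frac1t\,\E\ip{Wg}{\Psi z}+\tr W^{\mathsf T}\Psi(\mathrm{Id}-B)\le\frac{2H\sqrt\eps}{t}N+H\sqrt{Nk}\le\frac N{2H}.\qedhere
\]
\end{proof}

Note that a matrix with $r$ entries of modulus at least $a$, in distinct rows and columns, has nuclear norm at least $ra$.

We claim that there is a set $J_0\supseteq I$ of $O(s)$ rows such that
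\begin{equation}\label{eq:J0}
|c_l(a_j+b_j)|\le\eta\qquad\text{for all }j,l\notin J_0 .
\end{equation}
Otherwise the matrix $(c_l(a_j+b_j))_{l,j\notin I}$ has $s$ entries of modulus above $\eta$ in distinct rows and columns. By \eqref{eq:TB}, half of the columns of this $s\times s$ submatrix have norm at most $CL$. Let $\Psi$ consist of these columns, and let $U$ consist of the corresponding $b_j$. For $z\in Q(U)$, the coefficients $z$ on $U$ and $-c(Uz)$ on $V$ form a bounded dependence of $Y$. Up to sign, its difference on pair $l$ is $c_l(\sum z_j(a_j+b_j))$. By \eqref{eq:match}, Lemma~\ref{lem:nuc} applies with $H=CL/\eta$ and with $\sigma$ consisting of $I$ and the indices $j$. This is a contradiction.

For $l\notin J_0$ put
\[
\tau_l=-c_l(b_l)\in[1-\eta,1+\eta],\qquad b_l'=b_l/\tau_l,\qquad n_l=a_l+b_l' .
\]
For a set $J\supseteq J_0$ of rows, write $|x|_J=\max_{l\notin J}|c_l(x)|$. Thus $c_l(n_l)=0$ and $|n_l|_{J_0}\le2\eta$.

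An \emph{atom} is a sum of at most two points, and its cost is the sum of their costs. A family $U$ of atoms is \emph{$H$-tame} if $\cost U\le H$ and $Z(U)\subseteq HZ(V)$. Given a point $x$ and a row $l\notin J_0$, put $\alpha=c_l(x)$ and define
\[
u=\begin{cases}x+|\alpha|a_l&\text{if }\alpha\le0,\\ x+\alpha b_l'&\text{if }\alpha>0,\end{cases}
\qquad\qquad\tilde u=u+\alpha a_l=x+\alpha_+n_l .
\]
We call $u$ a \emph{special atom} with \emph{own row} $l$, and its sign is that of $\alpha$. Note that $c_l(u)=0$. A single point counts as a special atom of either sign, with $\alpha=0$.

\begin{lemma}\label{lem:gad}
Let $H$ be moderate.
\begin{enumerate}
\item[(a)] Let $X$ be a family of $n$ points and $w\in[1,\infty)^Y$, with $X\cup wY$ balanced and of cost at most $H$. Then at most $n/0.9+Cs$ rows $l\notin J_0$ satisfy both $\min(w_{a_l},w_{b_l})\le H$ and $|w_{a_l}-\tau_lw_{b_l}|\ge1/H$.
\item[(b)] Let $U$ be an $H$-tame family of $n$ atoms. There is a set $\sigma$ of at most $2.3n+Cs$ rows such that every $z\in Q(U)$ has $|c_l(Uz)|\ge1/H$ for at most $(n+s)/H$ rows $l\notin\sigma$.
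\item[(c)] If the atoms in (b) are special and of one sign, then the same holds for $c_l(\sum z_u\tilde u)$, with $|\sigma|\le1.2n+Cs$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply Lemma~\ref{lem:del}(b) to these pairs, with $k=Cs$. Take $p_l=b_l$ if $w_{a_l}>\tau_lw_{b_l}$, and $p_l=a_l$ otherwise. Its hypothesis follows from \eqref{eq:match} and $|\tau_l-1|\le\eta$. If there were more pairs than claimed, we could delete $n+2s$ members of $X\cup wY$, contrary to \eqref{eq:ass}.

(b) Let $z\in Q(U)$ and $t\in[-1,1]$. Write $2\Sigma U=Ve$ with $\|e\|_\infty\le2H$. Let $X$ consist of the at most $2n$ points in $(2+tz)U$, and put $w=(2H+2)\mathbf 1-e-tc(Uz)$. Then $X\cup wY$ is balanced, and $w_{a_l}-\tau_lw_{b_l}$ is an affine function of $t$ with slope $-c_l(Uz)$. Let $H'$ be moderate. If the slope has modulus at least $1/H'$ and $t$ is uniform, then the value has modulus at least $1/(100H')$ with probability at least $0.99$. By (a), there are at most $2.25n+Cs$ such rows. Now apply Lemma~\ref{lem:avg}.

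(c) Argue as in (b), but add the multiples of $a_l$ or $b_l$ contained in the atoms to the weights $w$. Then $|X|\le n$, and the slope becomes $-c_l(\sum z_u\tilde u)$. Since the atoms have one sign, one weight in each pair remains moderate.
\end{proof}

\begin{lemma}\label{lem:two}
Let $H$ be moderate, and let $U$ be an $H$-tame family of $n$ special atoms of one sign. Suppose that there are $2n$ distinct rows, two for each $u\in U$, on which $|c_l(\tilde u)|\ge1/H$. Then $n\le Cs$.
\end{lemma}

\begin{proof}
Suppose that $n/s$ is large. Let $H'=\ell H$, and take $\sigma$ from Lemma~\ref{lem:gad}(c) with parameter $(H')^{50}$. At least $n/2$ of the $2n$ rows lie outside $\sigma$ and are the own row of at most ten atoms. Divide each such row of the matrix $(c_l(\tilde u))$ by the maximum of $1$ and the values $|\alpha|$ of the atoms owning it.

Each of these rows still has an entry of modulus at least $1/H$. It lies in the column of the atom the row was chosen for, or of an atom owning the row. Each column serves at most three rows in this way, so $n/6$ of these entries lie in distinct rows and columns. By \eqref{eq:TB}, at least $n/12$ of their columns have norm at most $CH$. Let $\Psi$ consist of these columns. Then $\|\Psi z\|_\infty\le11$ for $z\in Q(U)$ supported on them. By Lemma~\ref{lem:gad}(b) and (c), Lemma~\ref{lem:nuc} applies with parameter $H'$. It gives $n/(12H)\le n/H'$, a contradiction.
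\end{proof}

\begin{lemma}\label{lem:flat}
Put $\delta=\ell^{-2C_0}/4$. For every moderate $H$ there is $\theta>0$, with $1/\theta$ moderate, such that the following holds. Let $U$ be an $H$-tame family of $n\ge\ell s/\delta$ atoms, and let $J\supseteq J_0$ satisfy $|J|\le\delta n$ and $\sum_u|u|_J\le\theta n$. Then there is a subspace $E\subseteq\R^U$ of codimension at most $4\delta n$ such that, for every bounded $z\in E$ with $\|c(Uz)\|_\infty\le1/H$, at most $\delta n$ rows have $|c_l(Uz)|=1/H$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gad}(b), there is a set $\sigma$ of at most $3n$ rows outside which at most $\delta n/2$ rows can be tight. We impose the conditions $c(Uz)_J=0$. We also impose $z_u=0$ for the atoms with $|c(u)_\sigma|>CH/\delta$ or $|u|_J>\theta/\delta$. By \eqref{eq:TB} there are at most $2\delta n$ of these. Let $\Phi$ be the matrix $(c_l(u))$ on the rows $\sigma\setminus J$ and the remaining atoms. If at most $\delta n$ of its singular values exceed $a=\sqrt{\delta/2}/H$, then $\delta n$ more conditions give $|\Phi z|^2\le\delta n/(2H^2)$, and we are done.

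Otherwise, let $W$ be the part of the polar factor of $\Phi$ that belongs to these singular values. The rows of the two matrices satisfy $\ip{\Phi_l}{W_l}\ge a|W_l|^2$, $|W_l|\le1$ and $\sum|W_l|^2\ge\delta n$. So at least $\delta n/2$ rows have $\ip{\Phi_l}{W_l}\ge a\delta/6$.

Keep each column independently with probability $p=\delta/100$. The restricted inner product of such a row has mean at least $pa\delta/6$ and variance at most $(\theta/\delta)^2$. For small $\theta$ we thus find a set $S$ of columns with $pn/4\le|S|\le2pn$, on which $\delta n/4$ rows have inner product at least $pa\delta/12$.

Let $H'$ be moderate and much larger than $H/\delta^4$. Apply Lemma~\ref{lem:gad}(b) to $S$ with parameter $(H')^{50}$. Its exceptional set has at most $\delta n/8$ rows. Let $\Psi$ be the submatrix of $\Phi$ on the columns $S$ and on $\delta n/8$ of our rows outside this set. Pairing $\Psi$ with the corresponding submatrix of $W$ shows that its nuclear norm is at least $pa\delta^2n/96$. This contradicts Lemma~\ref{lem:nuc} with parameter $H'$.
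\end{proof}

\subsection{Sparsifying atoms}

A \emph{mass} on a family $U$ is a linear form on $\R^U$ with non-negative coefficients. Weights $w$ \emph{preserve} it up to a given factor if its values at $w$ and at $\mathbf 1$ agree up to that factor.

\begin{lemma}\label{lem:sparse}
There is an absolute $C_1$ such that for every moderate $H$ there is $\theta>0$, with $1/\theta$ moderate, for which the following holds. Let $U$ be an $H$-tame family of atoms. Let $J\supseteq J_0$, $s+|J|\le N\le d^2$ and $\sum_u|u|_J\le\theta N$. Given at most $N$ masses, there are weights $w\ge0$ that preserve the cost and these masses up to a factor $1\pm1/H$, such that $|wU|\le\ell^{C_1}N$ and
\[
\|c(\Sigma(wU)-\Sigma U)\|_\infty\le\frac1H,\qquad\frac12h_U-\frac1Hh_V\le h_{wU}\le2h_U+\frac1Hh_V .
\]
Suppose moreover that $U$ is split into at most $d^2$ groups, each carrying a mass that is positive exactly on that group. Then these masses can be preserved as well. In this case the bound $\ell^{C_1}N$ counts only the atoms of $wU$ that are not alone in their group.
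\end{lemma}

\begin{proof}
We may assume $H\ge\ell$. Add the cost and $\sum w_u|u|_J$ to the given masses.

\emph{Sampling rates.} By \eqref{eq:TB} and the hypothesis, $\sum_u\|c(u)\|_\infty\le CHN$. Given a probability vector $\beta$ on the rows, let $\hat\beta$ be the empirical distribution of $N$ independent samples from it. Then $|u|_{\hat\beta}^2$ has mean $|u|_\beta^2$ and variance at most $\|c(u)\|_\infty^2|u|_\beta^2/N$. Chebyshev's inequality gives $|u|_\beta\le3\E|u|_{\hat\beta}+3\|c(u)\|_\infty/\sqrt N$. By \eqref{eq:TB},
\[
\Gamma:=\max_\beta\sum_u|u|_\beta\le CH\sqrt N .
\]
At the maximizing $\beta$, differentiation towards row $l$ gives $\sum_{u\ne0}c_l(u)^2/|u|_\beta\le\Gamma$. Let $q_u$ be the sum of $\Gamma|u|_\beta/H^2$, of $\|c(u)\|_\infty/H$, and of the shares of $u$ in the given masses. Then
\[
\sum_uq_u\le CN,\qquad\|c(u)\|_\infty\le Hq_u,\qquad\sum_u\frac{c_l(u)^2}{q_u}\le H^2\quad\text{for all }l .
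\]

\emph{Random sampling.} Put $\lambda=H^{10}\log^2d$. If there are no groups, keep the atoms independently with probabilities $\min(1,\lambda^2q_u)$. If there are groups, let $t_u$ be the share of $u$ in the mass of its group, and treat only the atoms with $t_u<\lambda q_u$ in this way. Among the other atoms of each group, if there are any, choose exactly one with probability proportional to $t_u$. In all cases, give a chosen atom the reciprocal of its probability as weight.

Every weight that is random is at most $1/(\lambda q_u)$. Let $\zeta_i$ be the independent random vectors obtained in this way. In each row they are bounded by $H/\lambda$, and their second moments sum to at most $H^2/\lambda$. By symmetrization, the contraction principle~\cite{LT} and Bernstein's inequality,
\[
\E\sup_{h_V(\xi)\le1}|h_{wU}(\xi)-h_U(\xi)|\le4\,\E\Big\|c\Big(\sum\pm\zeta_i\Big)\Big\|_\infty\le CH\sqrt{\frac{\log d}\lambda}.
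\]
The same bound holds for $\E\|c(\Sigma(wU)-\Sigma U)\|_\infty$. For each normalized mass, the terms that fluctuate are at most $1/\lambda$, so Bernstein's inequality applies to the masses as well. Hence there is an outcome in which all these errors are at most $H^{-2}$ and there are at most $C\lambda^2N$ \emph{active} atoms. Here all atoms are active if there are no groups. Otherwise, the active atoms are those not alone in their group.

\emph{Partial colouring.} While there are $n>\ell^{C_1}N$ active atoms, apply Lemma~\ref{lem:col} to them with $\delta=\ell^{-2}$ and $W=H^{-4}Z(V)$, using the forms $H^4c_l(Uz)$. Its hypothesis is supplied by Lemma~\ref{lem:flat} with parameter $H^4\ell^{2C_0}$, provided that $C_1\ge2C_0+2$. Let $E'$ be the subspace that preserves all masses exactly. Its codimension is at most $n/2+N+2$.

Each step removes a tenth of the active atoms. So there are $O(\log\lambda)=O(\ell)$ steps, which is fewer than $\ell^2/10$. The errors therefore stay within the stated bounds. In particular, the family remains $3H$-tame and keeps $\sum|u|_J\le2\theta N$, so Lemma~\ref{lem:flat} applies at every step.
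\end{proof}

\subsection{A fresh selection}

We first show that the members of $M$ lie close to the axes $a_l$.

\begin{lemma}\label{lem:axes}
Let $\theta>0$ with $1/\theta$ moderate. For some $N\le Cs$ there is a set $J\supseteq J_0$ of at most $N$ rows, and an assignment of rows $l(x)\notin J$ to some of the $x\in M$, with the following property. Put $\alpha_x=c_{l(x)}(x)$ and $r_x=x-\alpha_xa_{l(x)}$ for assigned $x$, and $r_x=x$ for the others. Then
\begin{equation}\label{eq:D}
\sum_{l(x)=l}|\alpha_x|\le5L\quad\text{for all }l,\qquad\sum_{x\in M}|r_x|_J+5L\sum_{l\notin J}|n_l|_J\le\theta N .
\end{equation}
\end{lemma}

\begin{proof}
We may decrease $\theta$ as Lemma~\ref{lem:sparse} requires. For $N\ge|V|$, we can take $J=V$. So it suffices to pass from $N$ to $N/2$ when $N\ge Cs$.

Let $U$ consist of the special atoms of the $x\in M$ with own rows $l(x)$, where unassigned $x$ stay single, and of the special atoms $5Ln_l=5Lb_l'+5La_l$ for $l\notin J_0$. This family is $CL^2$-tame. By \eqref{eq:D} and $|n_l|_{J_0}\le2\eta$, it satisfies $\sum|u|_J\le3\theta N$.

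Start with $J'=J_0$, and give every row load $0$. Go through the atoms, cutting each into proportional pieces. A piece $u$ receives the two rows outside the current $J'$ on which $|c_l(\tilde u)|$ is largest. Its \emph{rate} is the smaller of these two values divided by $\theta$, and this rate is added to the loads of both rows. We end a piece as soon as a load reaches $1$, and then put that row into $J'$. We stop if the total rate reaches $N/10$.

Suppose that this happens. Pack the rows into at most $N/2$ bins, each of total load at most $1$. Apply Lemma~\ref{lem:sparse} to the pieces, with $3N$ in place of $N$, preserving the total rate and the loads of the bins. In the resulting family, every row has load at most $2$, and the atoms of rate at least $\ell^{-C_1-1}$ have total rate at least $N/40$. We can thus choose greedily $N/320$ such atoms that have one sign and disjoint pairs of rows. This contradicts Lemma~\ref{lem:two}.

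So all atoms are used up, and $|J'|\le|J_0|+N/5$. Moreover, the second largest values of $|c_l(\tilde u)|$ outside $J'$ sum over $U$ to at most $\theta N/10$. For $u=5Ln_l$ with $l\notin J'$, this value is $5L|n_l|_{J'}$. Hence
\[
5L\sum_{l\notin J_0}|n_l|_{J'}\le\frac{\theta N}{10}+10L\eta N\le\frac{\theta N}5 .
\]
Assign each $x\in M$ to the row outside $J'$ on which its vector $\tilde u$ is largest. Recall that $x=\tilde u-(\alpha_x)_+n_{l(x)}$ in terms of the old assignment. So the new residuals satisfy $\sum|r_x|_{J'}\le\theta N/10+\theta N/5$.

By \eqref{eq:TB}, at most $|I|$ rows violate the first condition in \eqref{eq:D}. Add them to $J'$ and declare their members unassigned. Now $|J'|\le N/2$, and \eqref{eq:D} holds with $N/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reset}]
Below we use Lemma~\ref{lem:sparse} three times, with $H=(\ell L)^{10}$ and with $N$ at most $\ell^Cs$. Apply Lemma~\ref{lem:axes} with a correspondingly small $\theta$. In this proof, the exponents in bounds of the form $\ell^Cs$ do not depend on $L$.

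\emph{The two sides of an axis have nearly equal weight.} Put $A_l^\pm=\sum_{l(x)=l}(\alpha_x)_\pm$. Since $\Sigma M=0$, the special atoms of the members of $M$ sum to $\sum_l(A_l^-a_l+A_l^+b_l')$. By Lemma~\ref{lem:sparse}, this vector equals $\Sigma X-Ve$, where $X$ is a family of $\ell^Cs$ points of moderate cost and $\|e\|_\infty\le1/H$. Start from the weights $20L$ on $Y$. Subtract $e$ on $V$, $A_l^-$ on $a_l$, and $A_l^+/\tau_l$ on $b_l$. The resulting weights $w$ make $X\cup wY$ balanced, and
\[
w_{a_l}-\tau_lw_{b_l}=A_l^+-A_l^--e_l+20L(1-\tau_l).
\]
By Lemma~\ref{lem:gad}(a), we have $|A_l^+-A_l^-|\le1/\ell$ for all but $\ell^Cs$ rows. Add the exceptional rows to $J$ and declare their members unassigned.

Let $M^+=M\cup Y$. It is balanced, its cost is at most $2$, and $h_V\le h_{M^+}$. For $l\notin J$, assign $a_l$ and $b_l$ to row $l$. Their residuals are $0$ and $\tau_ln_l$. Call the other $\ell^Cs$ members of $Y$ \emph{spare}. The members assigned to $l$ form two groups according to the sign of $\alpha_x$; those with $\alpha_x=0$ are declared unassigned. The two values of $\sum|\alpha_x|$ are at least $1/2$ and differ by at most $2/\ell$. Shrink the heavier group so that both values equal some $A_l$. The resulting family $M^\circ$ satisfies
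\[
\Sigma M^\circ\in\frac4\ell Z(M^+),\qquad h_{M^\circ}\ge\frac12h_{M^+}.
\]
Let $S$ be the family of its unassigned members, including the spare ones.

\emph{Representatives.} Apply the second part of Lemma~\ref{lem:sparse} to the special atoms of the assigned members of $M^\circ$. Use the groups above, with masses $|\alpha_x|$, and preserve also the cost of the points $x$ and the sum of the $|r_x|_J$. Then rescale each group so that its mass is exactly $A_l$. Let $R$ be the family of the weighted points $x$ so obtained. The multiples of $a_l$ and $b_l$ in the atoms have the same sum as before. Therefore
\[
\Sigma R+\Sigma S-\Sigma M^\circ\in\frac1\ell Z(V).
\]
Also $\cost R\le C$, $Z(R)\subseteq CL^2Z(V)$, and the residuals of $R$ satisfy $\sum|r_x|_J\le C\theta s$. Apart from $\ell^Cs$ points, $R$ consists of pairs $y_l^+,y_l^-$ that are alone in their groups and have $c_l(y_l^\pm)=\pm A_l$. Add the rows of the other points to $J$.

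\emph{The new system.} Take one copy of $M^\circ$, two copies of $R$ and three more copies of $S$. Set the copies of the spare points aside, and organize the rest into a family $F$ of atoms as follows. For $l\notin J$, form the atom $y_l^++y_l^-$. For each $x\in M^\circ$ assigned to such an $l$, form the atom $x+(|\alpha_x|/A_l)\,y_l^\mp$, where the sign is opposite to that of $\alpha_x$. These atoms use exactly two copies of each $y_l^\pm$. All remaining points are single atoms.

The family $F$ has cost at most $C$, is $CL^2$-tame, and satisfies $\sum_{u\in F}|u|_J\le C\theta s$. Let $wF$ be given by Lemma~\ref{lem:sparse}. Let $Y_1$ consist of $R$, of the points in the atoms of $wF$, and of the points set aside. Let $V_1=Y_1\setminus\{y_l^-:l\notin J\}$. Then $\cost Y_1\le C$, and both $V_1$ and $Y_1\setminus V_1$ have at most $d+\ell^Cs$ members. Furthermore,
\[
\Sigma Y_1\in\Sigma M^\circ+3(\Sigma R+\Sigma S)+\frac1\ell Z(V)\subseteq\frac C\ell Z(M^+).
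\]
Apply the triangle inequality to the atoms of $F$, and use $h_F\le2h_{wF}+2h_V/H$. This gives
\[
h_{M^+}+h_{Y_1}\le C(h_{V_1}+h_F)\le Ch_{V_1}+\frac C\ell h_{M^+}.
\]
Hence $h_{M^+}+h_{Y_1}\le Ch_{V_1}$. In particular $\Sigma Y_1\in\frac12Z(V_1)$, so $Y_1$ becomes balanced after the members of $V_1$ are multiplied by suitable factors in $[1/2,3/2]$. Dividing by a constant yields the required system.
\end{proof}

\subsection{The geometric consequences}

Let $\sum\mu_i=1$, take $w$ from Theorem~\ref{thm:zon}, and let $\sigma$ be its support. Since $\sum w_ix_i=0$, we have for every $\xi\in\R^d$
\begin{equation}\label{eq:supp}
\Lambda(d)\max_{i\in\sigma}\ip{x_i}\xi\ge\sum w_i\ip{x_i}\xi_+=\frac12\sum w_i|\ip{x_i}\xi|\ge\frac12\sum\mu_i|\ip{x_i}\xi| .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:john}]
Taking traces gives $\sum\alpha_i=d$. For a unit vector $\xi$, we have $\sum\alpha_i|\ip{u_i}\xi|\ge\sum\alpha_i\ip{u_i}\xi^2=1$. Apply \eqref{eq:supp} with $\mu_i=\alpha_i/d$.
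\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:st}]
Let $x_i$ be the vertices. Using a triangulation, write each $v\in S^{d-1}$ as a convex combination $\sum\lambda_i(v)x_i$ with measurable coefficients. Put $\mu_i=\E\lambda_i(v)$, where $v$ is uniform on the sphere. Then $\sum\mu_i=1$, $\sum\mu_ix_i=0$, and
\[
\sum\mu_i|\ip{x_i}\xi|\ge\E|\ip v\xi|\ge\sqrt{\frac2{\pi d}}\,|\xi| .
\]
The claim follows from \eqref{eq:supp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:helly}]
We may assume that $0$ is an interior point of $K$ and that $\diam K=1$. The polar sets $K_i^\circ$ are compact, and the convex hull of their union is $K^\circ\supseteq B^d$. So the convex hull of some finite subset of this union contains $0.9B^d$. Apply Corollary~\ref{cor:st} to it, and choose for each selected point an index $i$ such that $K_i^\circ$ contains it. These indices form a set $\sigma$ with $|\sigma|\le2d$. By polarity, $K_\sigma\subseteq3\Lambda(d)\sqrt d\,B^d$.
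\end{proof}

\noindent\emph{Remark.} The factor $\Lambda(d)$ originates in Lemma~\ref{lem:sparse}. Random sampling leaves too many atoms by a power of $\log d$. Removing them takes $O(\log\log d)$ partial colourings, whose errors we simply add up. All other non-constant parameters in the proof are powers of this number of steps.

\end{document}
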